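\documentclass[12pt]{article}
\usepackage{a4,amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\dist}{\mathop{\mathrm{dist}}\nolimits}
\newcommand{\id}{{\rm id}}
\newcommand{\Lc}{\mathscr{L}}
\newcommand{\Pc}{\mathscr{P}}
\newcommand{\Tc}{\mathscr{T}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\ho}{\widehat\omega}

\title{Hyperbolic entropy of singular holomorphic foliations in higher dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a holomorphic foliation by hyperbolic Riemann surfaces on a compact complex manifold of any dimension has finite hyperbolic entropy when its singularities are non-degenerate. The singular set may have positive dimension. This settles a conjecture of Dinh, Nguy\^en and Sibony. Some condition on the singularities is necessary: in every dimension at least 4, we construct a Brody hyperbolic foliation with infinite entropy.
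\end{abstract}

\noindent
{\bf Classification AMS 2020:} 37F75, 37B40, 32U05.

\section{Introduction}

Let $X$ be a compact complex manifold of dimension $k\geq 2$ with a Hermitian metric $\omega$. A {\it foliation} $(X,\Lc,E)$ is given locally by a holomorphic vector field $v$, determined up to a nowhere vanishing factor, whose zero set $E$ has codimension at least 2. Its leaves are the integral curves in $X\setminus E$. It is {\it hyperbolic} if each leaf $L_x$ has a universal covering $\phi_x:\D\to L_x$, normalized by $\phi_x(0)=x$. It is {\it Brody hyperbolic} if moreover $\eta(x):=\|D\phi_x(0)\|$ is bounded. For $x\in E$, let $\phi_x$ be the constant map $x$.

Let $\D_R\subset\D$ be the disc of center $0$ and Poincar\'e radius $R$. Following Dinh, Nguy\^en and Sibony \cite{DNS1}, put
$$\dist_R(x,y):=\inf_{\theta\in\mathbb R}\ \sup_{\xi\in\D_R}\dist\big(\phi_x(\xi),\phi_y(e^{i\theta}\xi)\big).$$
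A set is {\it $(R,\epsilon)$-separated} if $\dist_R>\epsilon$ for each pair of its distinct points. If $M(R,\epsilon)$ is the largest cardinality of such a set, the {\it hyperbolic entropy} is
$$h(\Lc):=\sup_{\epsilon>0}\ \limsup_{R\to\infty}{1\over R}\log M(R,\epsilon).$$

\begin{definition}\label{def_nd}\rm
A point $e\in E$ is {\it non-degenerate} if there are coordinates $z=(z',z'')\in\C^m\times\C^{k-m}$ near $e$ in which $E=\{z'=0\}$ and, writing $v=(v',v'')$, the matrix $\partial v'/\partial z'$ is invertible at $e$.
\end{definition}

For an isolated singularity, this just says that $Dv(e)$ is invertible. Resonances and small divisors are allowed. Our main theorem is the following.

\begin{theorem}\label{th_main}
Let $(X,\Lc,E)$ be a hyperbolic foliation with non-degenerate singularities on a compact complex manifold of any dimension. Then there is $c>0$ such that $M(R,e^{-R})\leq e^{cR}$ for all large $R$. In particular, $h(\Lc)$ is finite.
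\end{theorem}

Dinh, Nguy\^en and Sibony \cite{DNS2} proved finiteness for Brody hyperbolic foliations with isolated linearizable singularities on surfaces, and conjectured it in every dimension. Bacher \cite{Ba2} extended their theorem to non-degenerate singularities, still on surfaces. This is the strongest earlier result known to us. Theorem \ref{th_main} contains both results and proves the conjecture.

By Glutsyuk \cite{Gl} and Lins Neto \cite{LN}, a foliation of degree at least 2 on $\P^k$ with isolated non-degenerate singularities is hyperbolic. This gives the next statement, which covers the generic foliation of each such degree.

\begin{corollary}
A foliation of degree at least $2$ on $\P^k$ whose singularities are isolated and non-degenerate has finite hyperbolic entropy.
\end{corollary}

Generic singularities of higher order can also be allowed. Call a singular point {\it ordinary} if, in coordinates centered there, $v=F+O(\|z\|^{d+1})$, where $F$ is homogeneous of degree $d\geq2$, vanishes only at $0$, and induces a section of $T\P^{k-1}\otimes\mathcal O(d-1)$ whose zeros are isolated and non-degenerate.

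\begin{corollary}\label{cor_ordinary}
Theorem \ref{th_main} remains true if each singular point is either non-degenerate or ordinary.
\end{corollary}

One would like to drop every assumption on the singularities. Our second theorem shows that this is impossible.

\begin{theorem}\label{th_infinite}
For every $k\geq4$, there is a Brody hyperbolic foliation on a projective manifold of dimension $k$ with $h(\Lc)=\infty$. More precisely, there are $\epsilon,c>0$ such that $\log M(R,\epsilon)\geq cR^2/(\log R)^2$ for all large $R$.
\end{theorem}

The singular set of this example is not discrete. We do not decide whether the entropy is finite for arbitrary isolated singularities, or for arbitrary singularities in dimensions 2 and 3.

The proofs in \cite{DNS2,Ba2} refine coverings of transversals by discs, and so they need one-dimensional holonomy. We use instead Gromov's idea of bounding entropy by the volume of a graph \cite{Gr}; see \cite{DS} for a local version. We construct one plurisubharmonic (p.s.h.) function of size $e^{O(R)}$ whose Monge--Amp\`ere measure gives mass at least $e^{-O(R)}$ to every Bowen ball that matters. The difficulty is that a passage near $E$ of hyperbolic length $n$ may expand distances by $\exp(e^{cn})$. We show that it multiplies the size of a potential by only $e^{O(n)}$.

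Section \ref{sec_metric} estimates the Poincar\'e metric and gives a criterion for two points to be close. The criterion adapts the comparison of leaves by projections in \cite{DNS1,DNS2}. Section \ref{sec_pot} contains the key lemma on potentials. It uses Taylor polynomials of high degree, in the spirit of Yomdin's work on analytic maps \cite{Yo}. Section \ref{sec_words} encodes paths in the leaves by words, and Section \ref{sec_end} completes the proof of Theorem \ref{th_main}. Section \ref{sec_example}, which is independent of the others, proves Theorem \ref{th_infinite}.

\bigskip\noindent
{\bf Main notation.} The Poincar\'e metric $\omega_P$ has curvature $-1$, and $\omega=\eta^2\omega_P$ on leaves. The associated distance and norm are $\dist_P$ and $\|\cdot\|_P$. The unit ball of $\C^k$ is $\B$. The time $R$ is always large. The letter $C$ and the symbols $\lesssim$, $\asymp$, $O(\cdot)$ refer to constants independent of $R$ and of the points considered. We put
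$$\nu(x):=\min\{1,\dist(x,E)\},\qquad \dd(x):=1+|\log\nu(x)|,$$
and call $\dd(x)$ the {\it depth} of $x$.

\bigskip\noindent
{\bf Charts.} In Sections \ref{sec_metric}--\ref{sec_end}, the hypotheses of Theorem \ref{th_main} are in force. Cover $X$ by finitely many small coordinate patches of two kinds. A {\it regular} patch has closure disjoint from $E$, and there we put $\sigma:=1$. A {\it singular} patch is as in Definition \ref{def_nd}, and there we put $\sigma:=z'$. Since $v$ and $\partial v/\partial z''$ are $O(\|z'\|)$, on a small singular patch we have
\begin{equation}\label{eq_nd}
\|v\|\asymp\|v'\|\asymp\|\sigma\|\asymp\nu\qquad\mbox{and}\qquad \|Dv\cdot v\|\gtrsim\|v\|.
\end{equation}
Take balls of a common small radius in these patches and rescale them. We obtain a constant $K\geq 6$ and finitely many charts $U_\alpha\simeq 2K\B$, with data $v_\alpha,\sigma_\alpha$ defined near their closures, such that the balls $\frac14\B_\alpha$ cover $X$ and
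\begin{equation}\label{eq_adj}
\B_\alpha\cap\B_\beta\neq\varnothing\quad\Longrightarrow\quad 6\B_\alpha\subset K\B_\beta.
\end{equation}
Here $r\B_\alpha$ is the ball $r\B$ of $U_\alpha$. The flow of $v_\alpha$ is written $\Phi_t$, and $L$ is a common bound for the $\|Dv_\alpha\|$.

\section{Poincar\'e metric and comparison of leaves}\label{sec_metric}

\begin{lemma}\label{lem_flow}
There is $c_1>0$ such that, for $z\in\frac34\B_\alpha\setminus E$ and $|t|\leq c_1\dd(z)$, the point $\Phi_t(z)$ is defined and lies in $\B_\alpha$.
\end{lemma}
\proof
Gronwall's lemma gives $\|v(\Phi_t(z))\|\leq e^{L|t|}\|v(z)\|$ as long as the orbit stays in the chart. Also $\|v(z)\|\lesssim e^{-\dd(z)}$. If $Lc_1\leq1/2$, the displacement is therefore $\lesssim c_1\dd(z)e^{-\dd(z)/2}\lesssim c_1$.
\endproof

For isolated singularities of Brody hyperbolic foliations, the next estimate is known \cite{CL,DNS2,Ba1}. We give a proof in our setting by a curvature argument of the kind used in \cite{Gl,LN,CL}.

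\begin{proposition}\label{prop_eta}
We have $\eta\asymp\nu\dd$ on $X\setminus E$. In particular, the foliation is Brody hyperbolic.
\end{proposition}
\proof
The lower bound follows from Lemma \ref{lem_flow} and the Schwarz lemma. For the upper bound, we first show that a holomorphic map $f$ from $r\D$ to a leaf, with image in one chart, satisfies
\begin{equation}\label{eq_local}
\|f'(0)\|\lesssim r^{-1}\nu(f(0))\,\dd(f(0)).
\end{equation}
In a regular chart, this is Cauchy's estimate. In a singular chart, put $\varphi:=\log\|v\|^2-C$, with $C$ so large that $\varphi\leq-1$. Then $|\varphi|\asymp\dd$. In terms of the flow time $t$ on a leaf, we have $\varphi_{t\bar t}\geq0$ and, by \eqref{eq_nd},
$$|\varphi_t|^2+\varphi_{t\bar t}={\|Dv\cdot v\|^2\over\|v\|^2}\gtrsim1.$$
Hence
$$\big(-\log(-\varphi)\big)_{t\bar t}={|\varphi_t|^2\over\varphi^2}+{\varphi_{t\bar t}\over|\varphi|}\gtrsim{1\over\varphi^2}.$$
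So the curvature of $|dt|^2/\varphi^2$ is at most a negative constant. The Ahlfors--Schwarz lemma gives \eqref{eq_local}.

Suppose that $\eta$ is unbounded. Brody's reparametrization lemma gives holomorphic maps $f_n$ from $n\D$ to leaves, with $\|f_n'\|\leq2$ and $\|f_n'(0)\|=1$, which converge along a subsequence to a non-constant map $f:\C\to X$. Apply \eqref{eq_local} on discs of a fixed small radius. We get $\|f_n'\|\lesssim(\nu\dd)\circ f_n$ on $(n-1)\D$. Thus $\dd(f_n(0))$ is bounded and the functions $\log\dd\circ f_n$ are uniformly Lipschitz. So $f$ avoids $E$ and has its image in a leaf. This contradicts hyperbolicity.

Hence $\eta$ is bounded, and each $\phi_x$ sends a disc of fixed radius into a chart. Now \eqref{eq_local} gives the upper bound.
\endproof

We next choose a metric in which the foliation has bounded geometry. With a partition of unity $\chi_\alpha$ subordinate to the $\B_\alpha$, define on $X\setminus E$
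$$\ho:=\sum_\alpha\chi_\alpha\Big(dd^c\|z_\alpha\|^2+{dd^c\|\sigma_\alpha\|^2\over\|\sigma_\alpha\|^2}\Big),$$
where $z_\alpha$ is the coordinate of $U_\alpha$. For $a\in K\B_\alpha\setminus E$, define the {\it normalized coordinates} at $a$ by
$$\pi_a(z):=\Big({z'-a'\over\nu(a)},\ z''-a''\Big)$$
in a singular chart, and by $\pi_a(z):=z-a$ in a regular one.

On a ball of fixed small radius in these coordinates, the following statements hold uniformly in $a$. We have $\nu\asymp\nu(a)$. The field $v_\alpha$ has norm $\asymp1$, by \eqref{eq_nd}. The metric $\ho$ is comparable to the Euclidean metric, because $\|d\sigma_\alpha\|\lesssim\|d\sigma_\beta\|+\nu\|dz\|$ on overlaps. Finally, the derivatives of $v_\alpha$ and $\ho$ of any given order are bounded, by Cauchy's estimates for $v_\alpha$ and $\sigma_\beta/\nu(a)$.

It follows that $\dd$ is Lipschitz for $\ho$. By Proposition \ref{prop_eta}, on leaves we have
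\begin{equation}\label{eq_metrics}
\ho\asymp|dt|^2\asymp\dd^2\omega_P.
\end{equation}
Consequently,
\begin{equation}\label{eq_lip}
\log\dd\ \mbox{ is Lipschitz along the leaves for the Poincar\'e metric.}
\end{equation}

Bounded geometry also gives a constant $c_2>0$ and flow boxes $V_a$, of uniform size in normalized coordinates, such that $V_a$ contains the $\ho$-ball of center $a$ and radius $10c_2$. If $c_2$ is small, they have the following property. Let $\delta$ be small and let $b$ be at $\ho$-distance $O(\delta)$ from $a$. Then each point of the disc of center $a$ and $\ho$-radius $c_2$ in $L_a$ has a unique $\ho$-nearest point on the plaque of $b$. We call the resulting map $\Pi_b$ a {\it $\delta$-projection}. It depends smoothly on the point and on the plaque, and it is the identity for the plaque of $a$. Hence
\begin{equation}\label{eq_proj}
\|\Pi_b-\id\|_{\mathscr C^1}\lesssim\delta\quad\mbox{in normalized coordinates.}
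\end{equation}
Its value at a point involves only the nearby part of the plaque, and so does not depend on the choice of flow box.

\begin{proposition}\label{prop_close}
There is a constant $A>1$ with the following property. Put $S:=AR$ and let $\delta\leq e^{-11R}$. Let $x,y\in X\setminus E$, and let $\psi:\overline\D_S\to L_y$ be locally the composition of $\phi_x$ with a $\delta$-projection. Assume that $\psi(0)$ is at $\ho$-distance $O(\delta)$ from $y$ in $L_y$. Then $\dist_R(x,y)\leq\frac12e^{-R}$.
\end{proposition}
\proof
Write $\psi=\phi_y\circ f$ with $\dist_P(0,f(0))\lesssim\delta$. We have $\dd\circ\psi\asymp\dd\circ\phi_x$. By \eqref{eq_metrics} and \eqref{eq_proj}, $f$ is locally $A_0$-bi-Lipschitz for the Poincar\'e metric, for a constant $A_0\geq1$, and $|\bar\partial f|\lesssim\delta|\partial f|$. Take $A:=6A_0$. Lifting geodesics issued from $f(0)$, we obtain an inverse branch $g:\overline\D_{5R}\to\D_S$ of $f$ with $g(f(0))=0$. It satisfies the same estimates as $f$.

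Write $\D_{5R}=r\D$, so that $1-r\lesssim e^{-5R}$. On this disc, $|\bar\partial f|\lesssim\delta e^{5R}\leq e^{-6R}$ in Euclidean terms. By the Cauchy--Pompeiu formula, $f=f_0+O(e^{-6R})$ with $f_0$ holomorphic on $r\D$. For a suitable $C$,
$$f_1(\xi):={f_0(r\xi)-f_0(0)\over1+Ce^{-6R}}$$
is a holomorphic self-map of $\D$ fixing $0$. Since $|Df|\lesssim e^R$ on $\D_R$, we have $|f-f_1|\lesssim e^{-4R}$ there. Construct $g_1$ from $g$ in the same way.

Put $b:=g_1(1/2)$. Then $|b|\leq1/2$ by the Schwarz lemma, and $f_1(b)=1/2+O(e^{-4R})$ because $f\circ g=\id$. The function $q(\xi):=f_1(\xi)/\xi$ thus satisfies $|q|\leq1$ and $1-|q(b)|\lesssim e^{-4R}$. Choose $\theta$ with $e^{-i\theta}q(b)>0$. The function $1-e^{-i\theta}q$ has non-negative real part, so Carath\'eodory's inequality bounds its modulus by $O(e^{-3R})$ on $\D_R$. Therefore $\dist_P(f(\xi),e^{i\theta}\xi)\lesssim e^{-2R}$ on $\D_R$. Since $\eta$ is bounded and $\dist(\psi,\phi_x)\lesssim\delta$, we get $\dist_R(x,y)\lesssim e^{-2R}$.
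\endproof

\section{Potentials and long passages}\label{sec_pot}

We work in one chart $U_\alpha$ and omit the index. Let $T$ be an integer larger than a suitable constant $T_0\geq 5$. Fix a holomorphic function $\tau$ on $\D$ with $\tau(0)=0$ and $|\tau|\leq T$, and a point $\zeta_*$ with $|\zeta_*|\leq1-4/T$. For $z\in K\B$, let $Z_z(\zeta)=\sum b_n(z)\zeta^n$ be the germ of solution of
$$Z'=\tau'\,v(Z),\qquad Z(0)=z.$$
Let $G$ be the set of $z$ such that $Z_z$ extends to a holomorphic map from $\D$ to $\B$. Put $N:=T^4$ and
$$H:=(b_0,\ldots,b_N),\qquad P_z(\zeta):=\sum_{n\leq N}b_n(z)\zeta^n,\qquad \rho(z):=\max_{|\zeta|\leq1-1/T}\|P_z(\zeta)\|.$$

The set $G$ may be extremely thin. The function $\rho$, which is defined on the whole ball $K\B$, separates it from the points whose orbits escape.

\begin{proposition}\label{prop_ext}
\begin{enumerate}
\item[(a)] The map $H$ is holomorphic on $K\B$. The functions $\log\rho$ and $\log(1+\|H\|^2)$ are p.s.h.\ and at most $T^5$. On $G$, we have $\|H\|\leq1$ and $\rho\leq2$.
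\item[(b)] If $\rho(z)<5$, then $Z_z$ extends to $\{|\zeta|<1-3/T\}$ with values in $6\B$. So $f(z):=Z_z(\zeta_*)$ is a holomorphic map from $\{\rho<5\}$ to $6\B$.
\item[(c)] Let $u$ be continuous and p.s.h.\ on $6\B$, with $0\leq u\leq B$. Then there is a continuous p.s.h.\ function $\widetilde u$ on $K\B$ such that $0\leq\widetilde u\leq T^6B$ and $\widetilde u=u\circ f$ on $W:=\{\rho<3\}$.
\end{enumerate}
\end{proposition}
\proof
(a) We have $|\tau(\zeta)|\leq T|\zeta|$. So, for a constant $c>0$, the map $(z,\zeta)\mapsto Z_z(\zeta)=\Phi_{\tau(\zeta)}(z)$ is holomorphic on $K\B\times(c/T)\D$ with values in $2K\B$. Hence $b_n$ is holomorphic and $\|b_n\|\leq2K(T/c)^n$. The two logarithms are therefore p.s.h.\ and at most $CT^4\log T\leq T^5$. For $z\in G$, Parseval's identity gives $\sum\|b_n(z)\|^2\leq1$. Then $\|P_z-Z_z\|\leq Te^{-T^3}\leq1$ for $|\zeta|\leq1-1/T$, and $\rho(z)\leq2$.

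(b) Consider the defect $\Delta:=P_z'-\tau'v(P_z)$. Cauchy's estimates give $|\tau'|\leq T^2$ and $\|\Delta\|\lesssim T^2$ for $|\zeta|\leq1-2/T$. Moreover, $\Delta$ vanishes to order at least $N$ at $0$. By the Schwarz lemma,
$$\|\Delta\|\lesssim T^2(1-1/T)^N\leq T^2e^{-T^3}\qquad\mbox{for }|\zeta|\leq1-3/T.$$
Apply Gronwall's lemma along each radius of this disc. As long as $Z_z$ stays in $6\B$, we get
$$\|Z_z-P_z\|\lesssim T^2e^{-T^3+LT^2}.$$
This is less than $1/2$ for large $T$. Since $\|P_z\|<5$, the solution exists on the whole disc and stays in $6\B$. It depends holomorphically on $(z,\zeta)$.

(c) Define
$$\widetilde u:=\begin{cases}\max\{u\circ f,\ 4B\log(\rho/3)\}&\mbox{on }\{\rho<5\},\\ 4B\log(\rho/3)&\mbox{on }\{\rho>4\}.\end{cases}$$
The two formulas agree on the overlap because $4\log(4/3)>1$. The required properties follow from (a).
\endproof

\section{Coding the paths in a leaf}\label{sec_words}

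Let $\hbar>0$ be a small constant. In the smallness conditions imposed on it below, the constants $C$ do not depend on $\hbar$. For an integer $n\geq1$, let $\Sigma_n\subset\C$ be the set of points at distance less than 1 from $[0,n]$.

A {\it passage of size $n$} in $U_\alpha$ is a holomorphic map $g$ from $\Sigma_n$ to a leaf such that
$$g(\Sigma_n)\subset\tfrac34\B_\alpha,\qquad\|g'\|_P\leq2\hbar,\qquad\dd(g(0))\leq e^n.$$
Its {\it time function} $\tau_g$ is defined by $g'=\tau_g'\,v_\alpha(g)$ and $\tau_g(0)=0$.

\begin{lemma}\label{lem_code}
There is a set $\Tc(\alpha,n)$ of at most $e^{O(n)}$ holomorphic functions on $\Sigma_n$, vanishing at $0$ and bounded by $e^{3n}$, with the following property. For each passage $g$ of size $n$ in $U_\alpha$, some $\tau\in\Tc(\alpha,n)$ satisfies
$$|\tau-\tau_g|\leq c_1\,\dd\circ g\ \mbox{ on }\Sigma_n\qquad\mbox{and}\qquad|\tau(n)-\tau_g(n)|\leq2\hbar.$$
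\end{lemma}
\proof
By \eqref{eq_metrics} and \eqref{eq_lip}, we have $|\tau_g'|\leq C\hbar\,\dd\circ g$, and $\log\dd\circ g$ is $C\hbar$-Lipschitz. For small $\hbar$, it follows that $\dd\circ g\leq e^{2n}$ and $|\tau_g|\leq e^{3n}$.

For $0\leq j\leq n$, let $m_j$ be the integer part of $\log\dd(g(j))$. Let $Q_j$ be the half-open square of the grid $\hbar e^{m_j}(\Z+i\Z)$ containing $\tau_g(j)$. Let $Q$ be the square of the grid $\hbar(\Z+i\Z)$ containing $\tau_g(n)$. We call these data the code of $g$.

There are at most $n+1$ choices for $(m_0,Q_0)$. We have $|m_{j+1}-m_j|\leq1$ and $|\tau_g(j+1)-\tau_g(j)|\leq C\hbar e^{m_j}$. So each $(m_j,Q_j)$ leaves a bounded number of choices for the next pair. Finally, $Q_n$ leaves $O(e^{4n})$ choices for $Q$. Thus there are $e^{O(n)}$ codes.

For each code that occurs, put in $\Tc(\alpha,n)$ the time function of one passage with that code. Let $\tau$ be the function chosen for the code of $g$. If $\zeta\in\Sigma_n$ and $|\zeta-j|\leq2$, then
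$$|\tau(\zeta)-\tau_g(\zeta)|\leq C\hbar e^{m_j}\leq c_1\dd(g(\zeta))$$
for small $\hbar$. The last inequality of the lemma holds because $\tau(n)$ and $\tau_g(n)$ belong to $Q$.
\endproof

A {\it letter} is a triple $a=(\alpha,n,\tau)$ with $\tau\in\Tc(\alpha,n)$. Its size is $|a|:=n$. Identify $\Sigma_n$ with $\D$ by a conformal map fixing $0$. The Poincar\'e density of $\Sigma_n$ is at most 2 on $[0,n]$. So the point $n$ corresponds to a point $\zeta_*$ with $1-|\zeta_*|\geq e^{-2n}$. We can thus apply Proposition \ref{prop_ext} with $T=T_a:=\lceil T_0e^{3n}\rceil$. Denote the resulting objects by $G_a,W_a,H_a,\rho_a,f_a$.

Fix a chart $U_{\alpha_0}$. A {\it word} is a finite sequence of letters $p=a_1\cdots a_m$, possibly empty, whose charts satisfy $\B_{\alpha_{j-1}}\cap\B_{\alpha_j}\neq\varnothing$ for $1\leq j\leq m$. Put $|p|:=\sum|a_j|$ and $f_p:=f_{a_m}\circ\cdots\circ f_{a_1}$. Let $W_p$ be the open set of $y\in6\B_{\alpha_0}$ such that $f_{a_1\cdots a_{j-1}}(y)\in W_{a_j}$ for all $j$. Define $G_p\subset W_p$ in the same way, using the sets $G_{a_j}$.

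For $y\in W_p\setminus E$, following the successive solutions along $[0,\zeta_*]$ gives a path $\gamma_p(y)$ in $L_y$ from $y$ to $f_p(y)$. It depends continuously on $y$. When a point $x\in G_p\setminus E$ is given, $\xi_p\in\D$ denotes the endpoint of the lift of $\gamma_p(x)$ by $\phi_x$ which starts at $0$.

By \eqref{eq_lip}, we can fix $A_1$ such that $\dd(x)>e^{A_1R}$ implies $\dd\geq e^R$ on $\phi_x(\D_R)$. Define
$$Y_{\alpha_0}:=\big\{x\in\tfrac14\B_{\alpha_0}\setminus E:\ \dd(x)\leq e^{A_1R}\big\}.$$
Recall that $S=AR$.

\begin{lemma}\label{lem_dense}
There is a constant $A_2$ with the following property. For $x\in Y_{\alpha_0}$ and $\xi\in\overline\D_S$, there is a word $p$ such that $|p|\leq A_2R$, $x\in G_p$, and $\xi_p$ is at distance less than $c_2$ from $\xi$ for the metric $\phi_x^*\ho$.
\end{lemma}
\proof
We start from the empty word and add letters. Suppose that $x\in G_p$ and $\dist_P(\xi_p,\xi)\leq S$. Choose $\alpha$ such that $z:=f_p(x)\in\frac14\B_\alpha$. Since $z$ lies in the unit ball of the preceding chart, any letter with chart $\alpha$ can be appended to $p$.

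Follow the geodesic from $\xi_p$ to $\xi$. Stop at the first point $\xi'$ whose image under $\phi_x$ leaves $\frac12\B_\alpha$, or at $\xi':=\xi$ if there is none. Put $\lambda:=\dist_P(\xi_p,\xi')$ and
$$n:=\big\lceil\max\{1,\ \lambda/\hbar,\ \log\dd(z)\}\big\rceil.$$
Composing $\zeta\mapsto\tanh(\lambda\zeta/2n)$ with an automorphism of $\D$, we get a holomorphic map $\gamma:\Sigma_n\to\D$. It sends $[0,n]$ onto the geodesic segment from $\xi_p$ to $\xi'$ and satisfies $\|\gamma'\|_P\leq2\hbar$. Since $\eta$ is bounded and $\hbar$ is small, $g:=\phi_x\circ\gamma$ is a passage of size $n$.

Take $\tau$ as in Lemma \ref{lem_code} and put $a:=(\alpha,n,\tau)$. By Lemma \ref{lem_flow}, the maps
$$g_s(\zeta):=\Phi_{s(\tau(\zeta)-\tau_g(\zeta))}(g(\zeta)),\qquad0\leq s\leq1,$$
are defined on $\Sigma_n$ with values in $\B_\alpha\cap L_x$. We have $g_s(0)=z$, $g_0=g$ and $g_1'=\tau'v_\alpha(g_1)$. Hence $z\in G_a$ and $x\in G_{pa}$. The homotopy $g_s$ shows that $\xi_{pa}$ is joined to $\xi'$ by the lift of a flow segment of duration at most $2\hbar$. By \eqref{eq_metrics}, these two points are at distance at most $C\hbar$, both for $\phi_x^*\ho$ and for $\omega_P$.

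If $\xi'=\xi$, we stop, and $pa$ has the required property for small $\hbar$. This last letter has size $O(R)$, by \eqref{eq_lip} and because $\xi_p\in\overline\D_{2S}$.

Otherwise, the image of the geodesic segment joins $\frac14\B_\alpha$ to the boundary of $\frac12\B_\alpha$. So $\lambda$ is at least a positive constant independent of $\hbar$, and $\eta\gtrsim1/\lambda$ at some point of that image. Since $\eta\asymp\nu\dd\lesssim1/\dd$, the depth of that point is at most $C\lambda$. By \eqref{eq_lip}, $\log\dd(z)\leq C\lambda$. For small $\hbar$, we conclude that
$$n\leq2\lambda/\hbar\qquad\mbox{and}\qquad\dist_P(\xi_{pa},\xi)\leq\dist_P(\xi_p,\xi)-\lambda/2.$$
So the construction terminates, and the letters other than the last one have total size at most $4S/\hbar$.
\endproof

\section{Proof of the finiteness theorem}\label{sec_end}

Let $\Pc$ be the set of words with $|p|\leq A_2R$. There are $e^{O(n)}$ letters of size $n$, and an integer $l\geq 1$ has $2^{l-1}$ ordered decompositions into positive integers. Hence $\#\Pc\leq e^{O(R)}$. For each word of $\Pc$, we also have $\prod T_{a_j}\leq e^{O(R)}$.

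For $x\in Y_{\alpha_0}$, let $\Pc(x)$ be the set of $p\in\Pc$ such that $x\in G_p$. It contains the empty word and the prefixes of its elements. For such $p$, the path $\gamma_p(x)$ has $\ho$-length $\lesssim\sum T_{a_j}^2$. Since $\dd$ is Lipschitz for $\ho$, there is an integer $D\leq e^{O(R)}$ with $\dd(f_p(x))\leq D$ for all these $x$ and $p$.

On each chart, consider the p.s.h.\ function
$$\varphi_\alpha:=\|z_\alpha\|^2+\sum_{j=0}^D\log\big(1+e^{2j}\|\sigma_\alpha\|^2\big).$$
We have $0\leq\varphi_\alpha\lesssim D^2$. Keeping only the first term and one term with $e^j\nu\asymp1$, we see that
\begin{equation}\label{eq_phi}
dd^c\varphi_\alpha\gtrsim\ho\qquad\mbox{on }K\B_\alpha\cap\{\dd\leq D+1\}.
\end{equation}

We attach a function $u_p$ on $6\B_{\alpha_0}$ to each $p\in\Pc$. For the empty word, take $\varphi_{\alpha_0}$. Otherwise, write $p=qa$, where the letter $a$ has chart $\alpha$. Apply Proposition \ref{prop_ext}(c) for $a$ to $\varphi_\alpha$, and add $\log(1+\|H_a\|^2)$ to the result. Then apply Proposition \ref{prop_ext}(c) successively for the letters of $q$, from last to first. Each step is possible by \eqref{eq_adj}. We obtain a continuous p.s.h.\ function with $0\leq u_p\leq e^{O(R)}$ and
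\begin{equation}\label{eq_up}
u_p=\varphi_\alpha\circ f_p+\log\big(1+\|H_a\circ f_q\|^2\big)\qquad\mbox{on }W_p.
\end{equation}
Put $u:=\sum_{p\in\Pc}u_p$. This function does not depend on $x$.

We use the Monge--Amp\`ere operator of Bedford and Taylor and two classical inequalities, see \cite[Chapter III]{De}. The Chern--Levine--Nirenberg inequality gives
\begin{equation}\label{eq_cln}
\int_{\B_{\alpha_0}}(dd^cu)^k\lesssim\|u\|_\infty^k\leq e^{O(R)}.
\end{equation}
Lelong's inequality says that a closed $k$-dimensional complex submanifold of a Euclidean ball of radius $\delta$, passing through the center, has volume at least $\pi^k\delta^{2k}/k!$. The dimension of the ball does not enter this bound.

Put $\delta:=e^{-A_3R}$, where $A_3\geq11$ is so large that $\delta\sqrt{T_a^4+1}\leq1/2$ whenever $|a|\leq A_2R$. For $x\in Y_{\alpha_0}$, let $F_x$ be the holomorphic map on $\bigcap_{p\in\Pc(x)}W_p$ whose components are
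$$\pi_{f_p(x)}\circ f_p\quad\mbox{for }p\in\Pc(x),\qquad H_a\circ f_q-H_a(f_q(x))\quad\mbox{for }qa\in\Pc(x).$$
Here the normalized coordinates are taken in the last chart of $p$. We have $F_x(x)=0$. Let $B_x$ be the connected component of $\{\|F_x\|<\delta\}$ containing $x$. Because of the empty word, $\overline{B_x}\subset\B_{\alpha_0}$.

\begin{lemma}\label{lem_mass}
We have $\int_{B_x}(dd^cu)^k\gtrsim\delta^{2k}$.
\end{lemma}
\proof
We show by induction on the number of letters that $\overline{B_x}\subset W_p$ for $p\in\Pc(x)$. Suppose that this holds for $q$, and let $qa\in\Pc(x)$. For $y\in B_x$, the Cauchy--Schwarz inequality gives
$$\rho_a(f_q(y))\leq\rho_a(f_q(x))+\delta\sqrt{T_a^4+1}\leq5/2.$$
This extends by continuity to $\overline{B_x}$, so $\overline{B_x}\subset W_{qa}$.

It follows that $F_x$ maps $B_x$ properly into the ball of radius $\delta$. It is an embedding because $\pi_x$ is among its components. Lelong's inequality gives $\int_{B_x}(dd^c\|F_x\|^2)^k\gtrsim\delta^{2k}$.

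On $B_x$, we have $\|H_a\circ f_q\|\leq2$ and $\dd\circ f_p\leq D+1$ for the words in $\Pc(x)$. The Levi form of $\log(1+\|w\|^2)$ is at least $1/25$ times that of $\|w\|^2$ when $\|w\|\leq2$, in any dimension. By \eqref{eq_phi} and \eqref{eq_up}, the function $\sum_{p\in\Pc(x)}u_p-c\|F_x\|^2$ is p.s.h.\ on $B_x$ for a constant $c>0$. The remaining $u_p$ are p.s.h.\ too. So $(dd^cu)^k\geq c^k(dd^c\|F_x\|^2)^k$ on $B_x$.
\endproof

\begin{lemma}\label{lem_bowen}
If $y\in B_x$, then $\dist_R(x,y)\leq\frac12e^{-R}$.
\end{lemma}
\proof
For $p\in\Pc(x)$, let $\Delta_p\subset\D$ be the disc of center $\xi_p$ and radius $c_2$ for $\phi_x^*\ho$. These discs cover $\overline\D_S$ by Lemma \ref{lem_dense}. The point $f_p(y)\in L_y$ is at $\ho$-distance $O(\delta)$ from $f_p(x)=\phi_x(\xi_p)$. So we can define $\psi:=\Pi_{f_p(y)}\circ\phi_x$ on $\Delta_p$.

We check that these definitions agree. Suppose that $\Delta_p$ meets $\Delta_{p'}$. Then $f_p(B_x)$ and $f_{p'}(B_x)$ lie in the flow box $V:=V_{f_p(x)}$. Let $\varpi:V\to\C^{k-1}$ be a holomorphic submersion whose fibers are the plaques. Near $x$, the map $\varpi\circ f_p$ is given by the holonomy along $\gamma_p(x)$. The map $\varpi\circ f_{p'}$ is given by the holonomy along $\gamma_{p'}(x)$, followed by a path in a plaque ending at $f_p(x)$. Both paths lift to paths from $0$ to $\xi_p$ in $\D$, so they are homotopic in $L_x$. Hence $\varpi\circ f_p=\varpi\circ f_{p'}$ near $x$.

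These maps are holomorphic and $B_x$ is connected, so they are equal on $B_x$. Thus $f_p(y)$ and $f_{p'}(y)$ lie on the same plaque, and the two definitions of $\psi$ coincide.

The empty word gives $\psi(0)=\Pi_y(x)$, which is at $\ho$-distance $O(\delta)$ from $y$ in $L_y$. Proposition \ref{prop_close} applies.
\endproof

\noindent
{\bf End of the proof of Theorem \ref{th_main}.}
Let $\Lambda$ be an $(R,e^{-R})$-separated set. By Lemma \ref{lem_bowen} and the triangle inequality, the sets $B_x$ with $x\in\Lambda\cap Y_{\alpha_0}$ are disjoint. Lemma \ref{lem_mass} and \eqref{eq_cln} give
$$\#(\Lambda\cap Y_{\alpha_0})\leq\delta^{-2k}e^{O(R)}\leq e^{O(R)}.$$
This holds for each of the finitely many choices of $\alpha_0$.

Every other point $x$ of $\Lambda$ lies in $E$ or has depth larger than $e^{A_1R}$. By Proposition \ref{prop_eta} and the choice of $A_1$, the set $\phi_x(\D_R)$ then has diameter at most $e^{-2R}$. So these points are at mutual distance at least $\frac12e^{-R}$ in $X$, and there are $O(e^{2kR})$ of them. \hfill$\square$

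\medskip\noindent
{\bf Proof of Corollary \ref{cor_ordinary}.}
Blow up the ordinary points, which are isolated in $E$ and finite in number. In coordinates $z=r(1,s)$, the lifted foliation is generated by
$$r^{1-d}v=r\big(F_1(1,s)+O(r)\big){\partial\over\partial r}+\sum_{j\geq2}\big(F_j(1,s)-s_jF_1(1,s)+O(r)\big){\partial\over\partial s_j}.$$
The exceptional divisor $\{r=0\}$ is invariant. At a zero on it, we have $F_1(1,s)\neq0$ because $F$ vanishes only at $0$. So the linear part is block triangular and invertible.

The leaves in the divisor are hyperbolic. For $k\geq3$, this is the theorem of Glutsyuk and Lins Neto. For $k=2$, the only leaf is a sphere with $d+1\geq3$ punctures. The other leaves are mapped biholomorphically onto the leaves of $\Lc$. Hence Theorem \ref{th_main} applies to the blown-up foliation. The blow-down map is surjective and Lipschitz, and it sends each map $\phi_x$ to the corresponding map for $\Lc$. The bound therefore descends to $X$, with a larger constant $c$. \hfill$\square$

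\section{A foliation with infinite entropy}\label{sec_example}

This section has its own notation. At a degenerate singularity, a loop of moderate hyperbolic length can have an enormous period in the flow time. We use this to make the holonomy test the divisibility of large integers. It suffices to treat $k=4$, since we can then multiply by curves along which the leaves are constant.

Let $\Sigma$ be a curve of genus 2 with a map $\Sigma\to\P^1$ of degree 2 that is unramified over $\{|z|\leq10\}$. Put $X:=\Sigma^4$ and $\mu:=(\log2)/(2\pi i)$. On $(\P^1)^4$, with coordinates $(w,u,y,s)$, consider
$$w{\partial\over\partial w}+\mu u{\partial\over\partial u}+\Big(-{wy\over u(w-1)}+{sw\over w+1}\Big){\partial\over\partial y}.$$
Pull this field back to $X$, and remove locally its poles and its zeros of codimension 1. We get a foliation $(X,\Lc,E)$. It is Brody hyperbolic because $X$ is compact and covered by $\D^4$.

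Identify the polydisc $\Omega:=(10\D)^4$ with a component of its preimage in $X$. The points of $\Omega$ with $w\neq0,\pm1$ and $u\neq0$ are regular. Write $w=e^\zeta$. For constants $\lambda\geq1$ and $s>0$, the equations
\begin{equation}\label{eq_ode}
u=\lambda^{-1}e^{\mu\zeta},\qquad dy=\lambda y\,\theta+s\,\beta,
\end{equation}
where
$$\theta:=-{e^{(1-\mu)\zeta}\over e^\zeta-1}\,d\zeta\qquad\mbox{and}\qquad\beta:={e^\zeta\over e^\zeta+1}\,d\zeta,$$
describe integral curves. Note that $|e^{\mu\zeta}|=2^{{\rm Im}\,\zeta/2\pi}$. The form $\theta$ has simple poles at the points $2\pi ij$, with residues $-2^{-j}$. The form $\beta$ has simple poles at the odd multiples of $\pi i$, with residue 1.

Near $0$, write $\theta=-d\zeta/\zeta+d\vartheta$ with $\vartheta$ holomorphic on $\{|\zeta|<2\pi\}$. Then
$$y_*(\zeta):=s\int_0^1t^\lambda e^{\lambda(\vartheta(\zeta)-\vartheta(t\zeta))}{\zeta e^{t\zeta}\over e^{t\zeta}+1}\,dt$$
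is a holomorphic solution of \eqref{eq_ode} for $|\zeta|<\pi$, and $|y_*|\leq se^{C\lambda}$ for $|\zeta|\leq2$. Any solution $y$ on the disc $\{|\zeta+1|<1\}$ differs from $y_*$ by a multiple of $\zeta^{-\lambda}e^{\lambda\vartheta}$. So on this disc
\begin{equation}\label{eq_blow}
|y(\zeta)-y_*(\zeta)|\geq|y(-1)-y_*(-1)|\;|\zeta|^{-\lambda}e^{-C\lambda}.
\end{equation}

Let $m$ be large, let $p_1,\ldots,p_m$ be the first $m$ odd primes, and put $n:=p_1\cdots p_m$. By Chebyshev's estimate, $\log n\lesssim m\log m$. All constants below are independent of $m$.

Zsigmondy's theorem \cite{Zs} says that for each integer $d\geq2$ other than 6, there is a prime modulo which 2 has order $d$. For each pair $J=\{j,l\}\subset\{1,\ldots,m\}$, choose such a prime $\ell_J$ for $d=p_jp_l$. These primes are distinct and divide $2^n-1$. For any set $G$ of pairs, put
$$q_G:=\prod_{J\in G}\ell_J<2^n\qquad\mbox{and}\qquad\lambda_G:=2^n\Big(1+{1\over q_G}\Big).$$

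For an integer $\kappa\geq0$, let $\gamma_\kappa$ be the following loop in the $\zeta$-plane. It goes vertically from $-1$ to $-1+\kappa\pi i$, turns once positively on the unit circle around $\kappa\pi i$, and comes back. For $J=\{j,l\}$, put $a:=n/p_j$ and $b:=n/p_l$, so that $a+b\leq8n/15$. Define
$$\gamma_J':=\gamma_{2(a+b)}\,\gamma_{2a}^{-1}\,\gamma_{2b}^{-1}\,\gamma_0\qquad\mbox{and}\qquad\Gamma_J:=\gamma_J'\,\gamma_1\,(\gamma_J')^{-1}\,\gamma_1^{-1}.$$

\begin{lemma}\label{lem_mono}
Take $\lambda=\lambda_G$. The monodromy of \eqref{eq_ode} along $\Gamma_J$ is trivial if $J\notin G$. If $J\in G$, it is a translation of $y(-1)$ by a number of modulus at least $se^{-C\lambda}$.
\end{lemma}
\proof
The monodromy along any loop is an affine map of $y(-1)$. Along $\gamma_1$, the residue theorem shows that it is the translation by
$$c:=2\pi is\exp\Big(-\lambda\int_{-1}^{\pi i}\theta\Big),\qquad|c|\geq se^{-C\lambda}.$$
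Along $\gamma_J'$, its linear part is
$$\chi:=\exp\big(-2\pi i\lambda(1-2^{-a})(1-2^{-b})\big),\qquad|\chi|=1.$$
So the monodromy along $\Gamma_J$ is a translation of modulus $|\chi-1||c|$.

With $q:=q_G$, we have
$$\lambda(1-2^{-a})(1-2^{-b})=2^{n-a-b}(q+1)\,{(2^a-1)(2^b-1)\over q}.$$
Since $q$ is odd, $\chi=1$ exactly when $q$ divides $(2^a-1)(2^b-1)$. A prime $\ell_{J'}$ divides $2^a-1$ exactly when $j\notin J'$, and it divides $2^b-1$ exactly when $l\notin J'$. So it fails to divide the product exactly when $J'=J$. Thus $\chi=1$ if $J\notin G$. If $J\in G$, then $\chi$ is a non-trivial $q$-th root of unity, and $|\chi-1|\geq1/q\geq1/\lambda$.
\endproof

Consider the half-strip
$$\Pi:=\{{\rm Re}\,\zeta<-1/2,\ -1<{\rm Im}\,\zeta<2\pi n\}.$$
On it, we have $|\theta|\lesssim e^{{\rm Re}\,\zeta}2^{-{\rm Im}\,\zeta/2\pi}|d\zeta|$ and $|\beta|\lesssim e^{{\rm Re}\,\zeta}|d\zeta|$. Follow an initial part of $\Gamma_J$. Then either move by a segment of length at most $1/2$ or, if the point reached is in $\Pi$, move in $\Pi$ by one vertical and one horizontal segment. Along any such path, $\int|\theta|\lesssim1$ and $\int|\beta|\lesssim n\leq\lambda_G$.

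Gronwall's lemma gives a constant $C_1$ such that the continuation of $y_*$ along these paths is bounded by $se^{C_1\lambda_G}$. We take $C_1$ so large that this also bounds $y_*$ for $|\zeta|\leq2$. Now choose
$$\lambda=\lambda_G,\qquad s=e^{-C_1\lambda_G},\qquad x_G:=\big(e^{-1},\ \lambda^{-1}e^{-\mu},\ y_*(-1),\ s\big)\in\Omega.$$
All the continuations just described satisfy $|w|\leq e^2$ and $|u|,|y|\leq1$. So they stay in $\Omega$ and, away from $\zeta=0$, take their values in the leaf of $x_G$.

For a small constant $r>0$, let $\Gamma_J^*$ be the path $\Gamma_J$ followed by the segment $[-1,-r]$. It stays at distance at least $r$ from $\pi i\Z$.

\begin{lemma}\label{lem_test}
There are constants $0<r<1/2$ and $C_2>0$ with the following properties, where $R_m:=C_2m\log m$.
\begin{enumerate}
\item[(a)] Let $J\in G$. Continue $y_*$ along a path that starts at $-1$ and stays pointwise within $r/2$ of $\Gamma_J^*$. Then $|y|>10$ at the endpoint.
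\item[(b)] Let $J\notin G$. The continuation of $y_*$ along $\Gamma_J^*$ defines a path in $L_{x_G}$ on which $e^{-1}\leq|w|\leq e$ and $|u|,|y|\leq1$. Its lift by $\phi_{x_G}$ starting at $0$ is contained in $\D_{R_m}$.
\end{enumerate}
\end{lemma}
\proof
(a) In $\C\setminus\pi i\Z$, the path is homotopic to $\Gamma_J$ followed by a path in $\{|\zeta+1|<1\}$ that ends at a point of modulus at most $2r$. By Lemma \ref{lem_mono}, \eqref{eq_blow} and the choice of $s$, the final value satisfies
$$|y|\geq(2r)^{-\lambda}e^{-C\lambda}-1,$$
with $C$ independent of $r$. We fix $r$ so small that this exceeds 10 for all $\lambda\geq1$.

(b) The path $\Gamma_J^*$ consists of at most twenty vertical segments, ten circles and the segment $[-1,-r]$. By Lemma \ref{lem_mono}, the solution on the last segment is $y_*$ again. The bounds on $w,u,y$ follow.

Along each vertical segment, the solution extends to a holomorphic map from $\Pi$ to the leaf. The segment has diameter $O(\log n)$ in the Poincar\'e metric of $\Pi$. To see this, move each of its points along $t\mapsto\zeta+(i-1)t$ for $0\leq t\leq n$. The distance to $\partial\Pi$ is then $\gtrsim1+t$, and the endpoints are at bounded Poincar\'e distance from one another.

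Around each point of a circle, the solution extends to a disc of radius $1/2$. Along the last segment, it extends to $\{|\zeta+1|<1\}$. By the Schwarz lemma, the lift of each vertical segment has diameter $O(\log n)$, and the lift of each other piece has bounded diameter. We conclude because $\log n\lesssim m\log m$.
\endproof

\noindent
{\bf End of the proof of Theorem \ref{th_infinite}.}
We show that the points $x_G$ are $(R_m,\epsilon)$-separated for a constant $\epsilon>0$. Let $G\neq G'$. Exchanging them if necessary, we can find $J\in G'\setminus G$. Let $\gamma$ be the path in $\D_{R_m}$ given by Lemma \ref{lem_test}(b) for $G$ and $J$.

Suppose that $\dist_{R_m}(x_G,x_{G'})\leq\epsilon$. After a rotation, $\phi_{x_{G'}}\circ\gamma$ stays within $2\epsilon$ of $\phi_{x_G}\circ\gamma$. The latter path lies in a fixed compact subset of $\Omega\cap\{w\neq0\}$. So, if $\epsilon$ is small in terms of $r$, the former path lies in $\Omega$. Moreover, its $w$-coordinate is the exponential of a path that starts at $-1$ and stays within $r/2$ of $\Gamma_J^*$.

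This path is contained in the leaf of $x_{G'}$ and avoids $w=0,\pm1$. Its other coordinates are therefore obtained by continuing the solution of \eqref{eq_ode} with the parameters of $G'$. By Lemma \ref{lem_test}(a), $|y|>10$ at its endpoint. This is impossible in $\Omega$.

There are $2^{m(m-1)/2}$ sets $G$. Hence
$$M(C_2m\log m,\epsilon)\geq2^{m(m-1)/2}$$
for all large $m$. Since $M(R,\epsilon)$ is non-decreasing in $R$, the theorem follows. \hfill$\square$

\small
\begin{thebibliography}{99}

\bibitem{Ba1}
Bacher F., Poincar\'e metric of holomorphic foliations with non-degenerate singularities, {\it Internat. J. Math.}, {\bf 34} (2023). {\tt arXiv:2206.08431}

\bibitem{Ba2}
Bacher F., Finiteness of hyperbolic entropy for holomorphic foliations with non-degenerate singularities, {\tt arXiv:2311.17236}

\bibitem{CL}
Canille Martins J.C. and Lins Neto A., Hermitian metrics inducing the Poincar\'e metric, in the leaves of a singular holomorphic foliation by curves, {\it Trans. Amer. Math. Soc.}, {\bf 356} (2004), 2963--2988.

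\bibitem{De}
Demailly J.-P., {\it Complex analytic and differential geometry}, online book, 2012.

\bibitem{DNS1}
Dinh T.-C., Nguy\^en V.-A. and Sibony N., Entropy for hyperbolic Riemann surface laminations I, {\tt arXiv:1105.2307}

\bibitem{DNS2}
Dinh T.-C., Nguy\^en V.-A. and Sibony N., Entropy for hyperbolic Riemann surface laminations II, {\tt arXiv:1109.4489}

\bibitem{DS}
Dinh T.-C. and Sibony N., Geometry of currents, intersection theory and dynamics of horizontal-like maps, {\it Ann. Inst. Fourier}, {\bf 56} (2006), 423--457.

\bibitem{Gl}
Glutsyuk A.A., Hyperbolicity of the leaves of a generic one-dimensional holomorphic foliation on a nonsingular projective algebraic variety, {\it Proc. Steklov Inst. Math.}, {\bf 213} (1996), 83--103.

\bibitem{Gr}
Gromov M., On the entropy of holomorphic maps, {\it Enseign. Math.}, {\bf 49} (2003), 217--235.

\bibitem{LN}
Lins Neto A., Uniformization and the Poincar\'e metric on the leaves of a foliation by curves, {\it Bol. Soc. Brasil. Mat. (N.S.)}, {\bf 31} (2000), 351--366.

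\bibitem{Yo}
Yomdin Y., Local complexity growth for iterations of real analytic mappings and semicontinuity moduli of the entropy, {\it Ergodic Theory Dynam. Systems}, {\bf 11} (1991), 583--602.

\bibitem{Zs}
Zsigmondy K., Zur Theorie der Potenzreste, {\it Monatsh. Math. Phys.}, {\bf 3} (1892), 265--284.

\end{thebibliography}
\end{document}
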